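\documentclass[leqno,12pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\makeatletter\let\c@equation\c@Thm\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\newenvironment{Proof}{\noindent{\bf Proof.}\ }{\hfill$\square$\par\medskip}
\newenvironment{Proofof}[1]{\noindent{\bf Proof of #1.}\ }{\hfill$\square$\par\medskip}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\newcommand{\BA}{\mathbb A}\newcommand{\BF}{\mathbb F}\newcommand{\BK}{\mathbb K}
\newcommand{\BP}{\mathbb P}\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\CE}{\mathcal E}\newcommand{\CF}{\mathcal F}\newcommand{\CK}{\mathcal K}
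\newcommand{\CM}{\mathcal M}\newcommand{\CO}{\mathcal O}\newcommand{\CR}{\mathcal R}
\newcommand{\CV}{\mathcal V}\newcommand{\CX}{\mathcal X}\newcommand{\CZ}{\mathcal Z}
\newcommand{\ab}{{\rm ab}}
\let\phi\varphi\let\epsilon\varepsilon\let\le\leqslant\let\ge\geqslant

\begin{document}

\title{Modular Forms on Moduli Spaces of Shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We develop the algebraic theory of modular forms on the moduli stacks of $G$-shtukas, for split groups of every type, any number of legs and any level. These stacks are neither proper nor of finite type. We prove that a K\"ocher principle nevertheless holds, so that every automorphic vector bundle has a finite dimensional space of global sections. We determine the growth of this dimension with the weight in terms of special values of the zeta function. We show that modular forms embed the whole coarse moduli space as an open subscheme of their $\Proj$, and that the ring of modular forms is never finitely generated.
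\end{abstract}

\addtocounter{section}{-1}
\section{Introduction}

Pink \cite{Pi} founded the algebraic theory of Drinfeld modular forms of arbitrary rank on the Satake compactification. His construction shows that the spaces of modular forms are finite dimensional, that they carry Hecke operators, and that the ring they form recovers the modular variety. The theory has since been compared with the analytic one \cite{BBP} and extended to integral models \cite{HY}. But Drinfeld modular varieties correspond to only one family of Shimura varieties, the ball quotients. The counterparts of general Shimura varieties are the moduli stacks of $G$-shtukas \cite{Va}, on which the Langlands correspondence over function fields is built \cite{VL}. In this article we prove the basic theorems on modular forms for these stacks.

\medskip
Let $X$ be a curve over $\BF_q$, and let $G$ be a split reductive group whose derived group $G'$ is almost simple and simply connected. Let $S$ be the geometric generic fiber of the stack of $G$-shtukas with level $N$, fixed determinant, and modifications bounded by coweights $\mu_1,\dots,\mu_n$. The role of the compact dual is played by the product $Y$ of the corresponding affine Schubert varieties. Every equivariant vector bundle $\CF$ on $Y$ defines an automorphic vector bundle $\CF_S$ on $S$.

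Pink's method does not carry over. The stack $S$ is not of finite type, so it has no compactification in the ordinary sense. Truncations of it have been compactified in several cases \cite{Dr}, \cite{LL}, \cite{ND}, but truncations are not preserved by Hecke correspondences. Even the right condition at infinity is therefore unclear.

\medskip
We show that no condition at infinity is needed. Our main results are the following. First, \emph{the space $H^0(S,\CF_S)$ is finite dimensional for every $\CF$} (Theorem \ref{Finite}). This is a K\"ocher principle, and it fails for Drinfeld modular varieties of rank $\ge2$, which are affine. Second, \emph{if $N\neq\varnothing$, then every ample equivariant line bundle $L$ on $Y$ satisfies}
$$\lim_{j\to\infty}\ \frac{\dim H^0(S,L_S^j)}{\dim H^0(Y,L^j)}\ =\ |G'(\CO_N)|\cdot\prod_i\zeta_X(1-d_i),$$
where the $d_i$ are the degrees of $G'$ (Theorem \ref{Dim}). Third, for the Hodge bundle $\omega_S$, \emph{the coarse moduli space of $S$ is an open subscheme of $\Proj\bigoplus_jH^0(S,\omega_S^j)$, and this ring is not finitely generated} (Theorem \ref{Ring}). The last two results are the analogues of Hirzebruch--Mumford proportionality \cite{Mu} and of the Baily--Borel embedding \cite{BB}. To our knowledge all three are new even for Drinfeld's shtukas of rank two.

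\medskip
Our tool is a sequence of rational \emph{period maps} $\pi_m\colon S\dashrightarrow Y$. They are defined \'etale locally, and $\pi_m$ records the position of an iterate of the shtuka at the $m$-th Frobenius twists of its legs. The classes $q^{-m}\pi_m^*L$ converge, and their limit replaces the ample sheaf on the Satake compactification. If a shtuka has bad reduction, its periods come very close to a subvariety of $Y$ of codimension at least two which moves much more slowly than the periods do. Hence the boundary has measure zero in codimension one, and the K\"ocher principle follows. The constant in the dimension formula is the normalized limit of the degrees of the $\pi_m$. In the last two sections we compute it for one leg and then let the legs collide.

\medskip
The closest earlier result is due to Feng, Yun and Zhang \cite{FYZ}. They define regularized Chern numbers of shtuka spaces as traces on the $\ell$-adic cohomology of ${\rm Bun}_G$ and find the same zeta values. Their method does not address sections of line bundles, and we do not use it. Determinants of cohomology of shtukas were used by Ding \cite{Di} to construct modular units. Our limit is Tate's, and it produces an adelic line bundle in the sense of Yuan and Zhang \cite{YZ}. Such limits also govern the infinitely generated rings of Siegel--Jacobi forms \cite{BBHJ}. The maps $\pi_m$ may be viewed as algebraic approximations of a Hodge--Tate period map; for an analytic one see \cite{LH}. Lemma \ref{Basis} is a form of the iterated $\phi$-lattices of Drinfeld \cite{Dr} and L.~Lafforgue \cite{LL}, and the last step of Section \ref{KP} follows the pattern of \cite{FKL}.

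We treat only generic legs and cohomology in degree zero, and we do not obtain an exact dimension formula.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Moduli spaces of shtukas}
\label{MS}

Let $X$ be a smooth projective geometrically connected curve over $\BF_q$ with function field $F$, ad\`ele ring $\BA$ and zeta function $\zeta_X$. Let $G$ be a split connected reductive group over $\BF_q$ whose derived group $G'$ is almost simple and simply connected. Fix a split maximal torus and a Borel subgroup $T\subset B\subset G$, and let $2\rho$ be the sum of the positive roots. Fix dominant coweights $\mu_1,\dots,\mu_n$ whose sum $\mu$ is a non-zero element of the coroot lattice.

Let $Y_i\subset G((z))/G[[z]]$ be the Schubert variety of $\mu_i$. It is normal \cite{Fa}. The product $Y:=\prod_iY_i$ is projective of dimension $d:=\langle2\rho,\mu\rangle\ge2$. The group $H:=G[[z]]^n$ acts on it, and \emph{equivariant} will mean equivariant under a quotient of $H$ of finite type. Equivariant line bundles are taken over $\BF_q$.

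Fix a faithful representation $V$ of $G$ over $\BF_q$ with basis $e_1,\dots,e_r$. A point $y\in Y$ defines lattices $\Lambda_i(y):=y_iV[[z]]$. For $b\gg0$ the formula
$$\omega\ :=\ \bigotimes_i\ \det\bigl(z^{-b}V[[z]]/\Lambda_i\bigr)\otimes\det\bigl(z^{-b}V[[z]]/V[[z]]\bigr)^{-1}$$
defines an ample equivariant line bundle on $Y$.

\medskip
Let $k$ be an algebraically closed field, and let $(x_1,\dots,x_n)\in X(k)^n$ lie over the generic point of $X^n$. We take $k$ countable; this matters only in Section \ref{KP}. The letter $\sigma$ denotes the $q$-Frobenius acting on coefficients, that is, trivially on $X$. Fix a local parameter $z_i$ at each $x_i$ and an effective divisor $N\subset X$.

A \emph{shtuka} over a $k$-scheme $Z$ consists of a $G$-bundle $E$ on $X\times Z$, an isomorphism $\tau\colon\sigma E\to E$ outside the \emph{legs} $x_i$ whose expansion at $x_i$ defines a point of $Y_i$, and a trivialization of $E$ over $N\times Z$ compatible with $\tau$. We write $\CV$ for the vector bundle associated to $E$ and $V$. The analogous objects for the torus $G/G'$ form a discrete stack over $k$. Fix one of them, $E^\ab$, which we call the \emph{determinant}.

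\begin{Def}
\label{SDef}
Let $S=S_N$ be the stack of shtukas together with an isomorphism between the induced $G/G'$-shtuka and $E^\ab$. For an equivariant vector bundle $\CF$ on $Y_k$, the \emph{automorphic vector bundle} $\CF_S$ is its pullback under the morphism $S\to[H\backslash Y]$ defined by $\tau$.
\end{Def}

We use the following facts from \cite[Prop.\,2.16, Thm.\,2.20]{Va}; see also \cite[\S2]{VL}. The stack $S$ is a separated Deligne--Mumford stack locally of finite type. Raising the level gives finite \'etale Galois coverings. Any quasi-compact open substack becomes a quasi-projective scheme at sufficiently high level, so $S$ has a coarse moduli scheme $|S|$. The stack $S$ is \'etale locally isomorphic to $Y_k$, compatibly with the Schubert strata, and hence normal of dimension $d$. Moreover, the morphism from $S$ to the stack of $\GL(V)$-shtukas with the same legs is finite \cite{Br}, \cite{Yu}.

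The next lemma is a global form of the usual proof of quasi-projectivity. For an auxiliary divisor $N'\subset X$ let $S'\to S$ be the $G(\CO_{N'})$-torsor of level $N'$ structures.

\begin{Lem}
\label{Theta}
Let $S_1\subset S$ be quasi-compact and open, and let $\infty\in X$ be a closed point. For $a\gg0$ and any $N'$ prime to $\infty$ of sufficiently large degree, the following holds. Over $S_1$ we have $H^1(\CV(a\infty))=0$, and the subspace $H^0(\CV(a\infty))\subset V\otimes\CO_{N'}$ defines a quasi-finite morphism $\beta$ from $S_1\times_SS'$ to a Grassmannian. There is a line bundle $\Theta$ on $S$ with $\Theta^{q-1}\cong\omega_S$ such that the Pl\"ucker coordinates of $\beta$ extend to sections spanning a $G(\CO_{N'})$-stable subspace of $H^0(S',\Theta)$.
\end{Lem}

\begin{Proof}
Choose $a$ such that over $S_1$ the bundle $\CV(a\infty)$ is globally generated and has no $H^1$. Let $h$ be its Euler characteristic, and put $\Theta:=\det R\Gamma(\CV(a\infty))^{-1}$. Replacing $\CV$ by $\sigma\CV$ changes $\Theta$ into $\Theta^q$, so comparing the two bundles at the legs gives $\Theta^{q-1}\cong\omega_S$. Any linear map $V\otimes\CO_{N'}\to\BF_q^h$ induces a morphism $R\Gamma(\CV(a\infty))\to\CO^h$ on all of $S'$. Its cone is locally a square matrix, whose determinant is a section of $\Theta$. These sections are permuted by $G(\CO_{N'})$, and over $S_1$ they span the Pl\"ucker coordinates.

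Suppose that two points with bundles $\CV$ and $\CV'$ give the same subspace $M$. Then $\CV(a\infty)$ and $\CV'(a\infty)$ are quotients of $M\otimes\CO_X$ which agree over $N'$. The homomorphism from the kernel of either quotient map to the other quotient vanishes over $N'$. All these bundles lie in a bounded family, so it is zero if $\deg N'$ is large. Thus $\CV\cong\CV'$ compatibly with the level structures. For the same reason the two maps $\tau$, which agree over $N'$, are equal. So the $\GL(V)$-shtukas are isomorphic, which leaves only finitely many points.
\end{Proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Period maps}
\label{PM}

The points $\sigma^mx_i\in X(k)$ for $m\in\BZ$ and $1\le i\le n$ are pairwise distinct.

\begin{Def}
A \emph{chart} consists of an \'etale morphism $U=\Spec A\to S$ with $A$ a domain, an affine open subset $X^\circ\subset X_k$ containing all $\sigma^mx_i$, and a trivialization of $E$ over $X^\circ\times_kU$.
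\end{Def}

The charts cover $S$. To see this, lift the bundle underlying $E^\ab$ to a $T$-bundle. As $G'$ is simply connected, \cite[Thm.\,3]{DS} and its proof show that, \'etale locally on $S$, the bundle $E$ is isomorphic to the induced $G$-bundle outside any given point of $X_k$. Moreover any line bundle on $X_k$ has a rational section whose divisor avoids all $\sigma^mx_i$, because these points are rational over the perfect closure of a finitely generated field.

Fix a chart. For a rational function $f$ on $X\times U$ let $f^{[m]}$ be the $n$-tuple of its Laurent expansions at the points $\sigma^mx_i$ in the parameters $\sigma^mz_i$, each renamed $z$. Thus $(\sigma f)^{[m+1]}=\sigma(f^{[m]})$. View $\tau$ as a $G$-valued function and put $\tau_m:=\tau\cdot\sigma\tau\cdots\sigma^{m-1}\tau$. Then $\tau_m^{[l]}\in H(A)$ for $l\ge m$.

\begin{Def}
The $m$-th \emph{period map} $\pi_m\colon U\to Y$ is the class of $\tau_{m+1}^{[m]}$.
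\end{Def}

By construction $\CF_S|U=\pi_0^*\CF$ and
\begin{equation}
\label{Cocycle}
\pi_{m+j}\ =\ \tau_j^{[m+j]}\cdot\sigma^j(\pi_m).
\end{equation}

By a \emph{valued field} we mean an algebraically closed field $K\supset k$ which is complete for a non-archimedean absolute value trivial on $k$. Let $K^\circ$ be its valuation ring and $\tilde K$ its residue field. The field $K(X)$ carries the Gauss norm, with residue field $\tilde K(X)$, and $|\sigma f|=|f|^q$. If $f\in K(X)$ has no pole in the residue disc of a point of $X(k)$, its Taylor coefficients there are bounded by $|f|$, and the expansion commutes with reduction.

A point $P\in S(K)$ has \emph{good reduction} if it extends to $K^\circ$, or equivalently if it lifts to a $K^\circ$-valued point of some chart. Otherwise it has \emph{bad reduction}. This is unaffected by extending $K$. Choose generators $u_1,\dots,u_t$ of the $k$-algebra $A$, and for $P\in U(K)$ put
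$$\partial(P)\ :=\ \log\max\{1,|u_1(P)|,\dots,|u_t(P)|\}.$$
From now on $C$ denotes various constants independent of $P$ and of the indices $m$, $j$, $l$. The entries of $\tau^{\pm1}$ on $V$ are combinations of functions on $X_k$ with coefficients in one finite dimensional subspace of $A$. Hence their Gauss norms, and all coefficients of $(\tau^{\pm1})^{[m]}$ for all $m\ge1$, are at most $e^{C\partial}$.

\medskip
For $y\in Y(K)=Y(K^\circ)$ the fiber $y^*\CF$ has a natural lattice and hence a norm. For $h\in H(K)$ let $|h|_b$ be the largest absolute value among the first $b$ Taylor coefficients of the entries of $h^{\pm1}$ on $V$.

\begin{Lem}
\label{Distort}
For any equivariant vector bundle $\CF$ there are $b$ and $C$ such that the isomorphism $y^*\CF\to(hy)^*\CF$ changes norms by a factor at most $|h|_b^C$, for all $y$ and $h$.
\end{Lem}

\begin{Proof}
This is clear for the constant bundle attached to an algebraic representation of $H$. It passes to subbundles, duals and tensor products. So it holds whenever $\CF^\vee$ is globally generated, and the general case follows by twisting with a power of $\omega$.
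\end{Proof}

Let $L$ be an equivariant line bundle. By (\ref{Cocycle}) the element $\tau_m^{[m]}$ defines an isomorphism $L_S^{q^m}|U\cong\pi_m^*L$. Let $\|\cdot\|_m$ be the norm on $P^*L_S$ whose $q^m$-th power is the natural norm on $\pi_m(P)^*L$.

\begin{Prop}
\label{Norm}
The norms $\|\cdot\|_m$ converge to a norm $\|\cdot\|$, with
$$\bigl|\log(\|\cdot\|/\|\cdot\|_m)\bigr|\ \le\ Cq^{-m}\partial.$$
This \emph{canonical norm} depends only on the point of $S(K)$. At a point of good reduction it is the norm defined by the integral lattice.
\end{Prop}

\begin{Proof}
We have $\pi_{m+1}=\tau^{[m+1]}\sigma(\pi_m)$, compatibly with the isomorphisms above. By Lemma \ref{Distort} the logarithms of $\|\cdot\|_{m+1}$ and $\|\cdot\|_m$ therefore differ by at most $Cq^{-m-1}\partial$. A change of chart multiplies $\pi_m(P)$ by $\gamma^{[m]}$ for a fixed $\gamma\in G(K(X))$, and these expansions are bounded independently of $m$. So the limit is unchanged. At a point of good reduction use a chart with $\partial=0$.
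\end{Proof}

\begin{Lem}
\label{Growth}
Let $\CF$ be an equivariant vector bundle. At all points $P\in U(K)$ of good reduction, every element of $H^0(S,\CF_S)$ has norm at most $e^{C\partial(P)}$ in $\pi_0(P)^*\CF$.
\end{Lem}

\begin{Proof}
The norm is at most $1$ in a second chart in which $P$ is integral. The two trivializations differ by some $\gamma$, and the matrix $\tau'=\gamma^{-1}\tau\,\sigma\gamma$ and its inverse have Gauss norm $\le1$. Hence $|\gamma|^q=|\tau^{-1}\gamma\tau'|\le e^{C\partial}|\gamma|$, and likewise for $\gamma^{-1}$. Thus $|\gamma^{\pm1}|\le e^{C\partial}$, and Lemma \ref{Distort} applies to $\gamma^{[0]}$.
\end{Proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Degenerating shtukas}
\label{DS}

Fix a chart, a valued field $K$ with a non-trivial absolute value, and a point $P\in U(K)$. Let $O\subset K(X)$ be the valuation ring of the Gauss norm. The map $\phi:=\tau\circ\sigma$ is a bijection of $V\otimes K(X)$. By means of $\tau_m$ we regard $\sigma^m\CV$ as a subsheaf $\CV_m$ of the constant sheaf $V\otimes K(X)$ on $X_K$. Then $\CV_{m+1}=\phi\CV_m$. The sheaves $\CV_m$ and $\CV_{m+1}$ differ only at the points $\sigma^mx_i$, where their completed stalks are $V\otimes K[[z]]$ and $\Lambda_i(\pi_m(P))$.

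Any vector bundle $\CE\subset V\otimes K(X)$ of rank $r$ extends to a vector bundle on $X_{K^\circ}$ whose sections are the sections of $\CE$ lying in $V\otimes O$. To construct it, choose a divisor $D$ with $V(-D)\subset\CE\subset V(D)$, extend $D$ over $K^\circ$, and extend the point $\CE/V(-D)$ of the Grassmannian of $H^0(V(D)/V(-D))$ over $K^\circ$. Let $\bar\CE\subset V\otimes\tilde K(X)$ be the closed fiber. Its formation commutes with $\sigma$ and with $\GL_r(O)$. Its stalk at a point depends only on the restriction of $\CE$ to the residue disc of that point.

\begin{Prop}
\label{Crit}
Let $g\in\GL_r(K(X))$ and $\CE_m:=g^{-1}\CV_m$. If $\bar\CE_{m+1}\cong\bar\CE_m$ for all large $m$, or if $\bar\CE_{m+1}\cong\sigma\bar\CE_m$ for all large $m$, then $P$ has good reduction.
\end{Prop}

\begin{Proof}
We may assume that $K$ is spherically complete with value group $\BR_{>0}$. Fix a closed point $\infty\in X$. There is an integer $a$ such that for all large $m$ the bundle $\bar\CE_m(a\infty)$ is globally generated and has no $H^1$.

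The norms $N_m(u):=|g^{-1}\phi^mu|^{1/q^m}$ on $V\otimes K(X)$ converge to a norm $N_\infty$, with ratios tending uniformly to $1$. It satisfies $N_\infty(\phi u)=N_\infty(u)^q$. By base change and Nakayama's lemma, the unit ball of $N_m$ is generated over $O$ by elements of the finite dimensional $K$-space $H^0(\CV_0(a\infty))$. Choose a basis of this space which is orthonormal for $N_\infty$, and let $N'$ be the norm whose unit ball is the free $O$-module $M$ that it generates. Then $N_\infty\le N'$. On the other hand, for any $\epsilon>0$ and large $m$, the generators just mentioned have $N'\le1+\epsilon$, so that $N'\le(1+\epsilon)N_m$. Hence $N'=N_\infty$ and $\phi M=M$.

Extend $\CV_0$ over $X_{K^\circ}$ using $M$ in place of $V\otimes O$. Since $\phi M=M$, the maps $\tau^{\pm1}$ extend with poles only along the legs. So the $\GL(V)$-shtuka has good reduction. As $S$ is finite over the stack of $\GL(V)$-shtukas, so does $P$.
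\end{Proof}

Let $\CK$ be the completion of $K(X)$ and $\CK^\circ$ its valuation ring.

\begin{Lem}
\label{Basis}
There exist $g\in\GL_r(\CK)$, a decomposition of the basis of $V$ into consecutive blocks numbered $0,\dots,t$, and an element $\varpi\in K$ with $0<|\varpi|<1$, such that
$$g^{-1}\tau\,\sigma g\ =\ h\Delta.$$
Here $\Delta$ is the scalar $\varpi^j$ on the $j$-th block, and $h\in\GL_r(\CK^\circ)$ is block upper triangular with block diagonal reduction.
\end{Lem}

\begin{Proof}
Define $N_\infty$ on $V\otimes\CK$ as above. Its non-zero values lie in at most $r$ classes of the torsion free group $\BR_{>0}/|K^\times|$, and this finite set is stable under taking $q$-th powers. So all values lie in $|K|$. The $\tilde K(X)$-space $\{N_\infty\le1\}/\{N_\infty<1\}$ therefore has some dimension $s$ with $1\le s\le r$, and $\phi$ acts bijectively on it. Lift a basis to a row $u$ of $s$ vectors. Then $\phi u=ua+u'$ with $a\in\GL_s(\CK^\circ)$ and $N_\infty(u')<1$. The map $y\mapsto(u'+\phi y)a^{-1}$ is a contraction of the ball $N_\infty(y)\le N_\infty(u')$, and its fixed point satisfies $\phi(u+y)=(u+y)a$.

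Repeating this on the quotient by the span of $u+y$ gives a basis in which the matrix $(a_{ij})$ of $\phi$ is block upper triangular, with diagonal blocks invertible over $\CK^\circ$. Multiply the $j$-th block of the basis by $c^j$ for a small $c\in K^\times$. The matrix becomes $h\Delta$ with $h_{ij}=c^{j-i}a_{ij}$ and $\varpi=c^{q-1}$.
\end{Proof}

The main result of this section says that bad reduction constrains the periods.

\begin{Prop}
\label{Bad}
Suppose that $P$ has bad reduction, and let $K_0\supset k$ be a dense subfield of $K$. Then there exist an exterior power $W=\bigwedge^sV$, integers $\nu_i$ with $\sum_i\nu_i\ge1$, an element $w\in W\otimes\CO(X^\circ)\otimes_kK_0$, and a non-zero $\bar w\in W\otimes\tilde K(X)$, such that infinitely many $m$ have the following property. There are constants $\vartheta<1$ and $C'$ such that for every $j\ge1$, with $l:=m+j$, some scalar multiple $w'=(w'_i)$ of $(\tau_j\sigma^jw)^{[l]}$ has coefficients in $K^\circ$ and satisfies:
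\begin{itemize}
\item[(a)] The constant term of $w'_i$ reduces to a non-zero multiple of $\bar w(\sigma^lx_i)\neq0$.
\item[(b)] $w'_i$ differs from an element of $z^{\nu_i}\bigwedge^s\Lambda_i(\pi_l(P))$ by a Laurent series whose coefficients are at most $C'\vartheta^{q^j}$.
\end{itemize}
\end{Prop}

\begin{Proof}
\emph{Step 1: a rational basis.} Take $g$ and $\Delta$ from Lemma \ref{Basis}. Call $s<r$ a \emph{break} if $e_s$ is the last vector of a block. For a break $s$, the vector $e:=e_1\wedge\dots\wedge e_s$ is an eigenvector of $h$. Replace $g$ by a close approximation in $\GL_r(K_0(X))$, and define $h$ anew by the same equation. Then $h\in\GL_r(O)$, its reduction $\bar h$ is block diagonal, and for every break we have
\begin{equation}
\label{Eigen}
|he-ae|\ \le\ \epsilon\ <\ |ge|/|{\textstyle\bigwedge^s}g|
\end{equation}
for some $\epsilon$ and some $a\in O^\times$. After multiplying $g$ by a scalar in $O^\times$ we may assume that its entries lie in $\CO(X^\circ)\otimes_kK_0$. Put $\CE_m:=g^{-1}\CV_m$, so that $\CE_{m+1}=h\Delta\sigma\CE_m$.

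\emph{Step 2: the instability grows.} Let $\delta_s(m)$ be the degree of the intersection of $\bar\CE_m$ with the span of $e_1,\dots,e_s$. Let $\delta(m)$ be the sum of the $\delta_s(m)$ over all breaks. We claim that $\delta(m)$ is non-decreasing and not eventually constant.

Let $y$ be the point of a Grassmannian corresponding to $\sigma\CE_m$ as above. In a basis adapted to the blocks, $\Delta$ multiplies each Pl\"ucker coordinate by a power of $\varpi$, whose exponent we call its weight. The largest weight of a non-zero coordinate of the reduction $\bar y$ equals a constant minus $\delta(m)$. The same formula holds for $\overline{\Delta y}$ and $\delta(m+1)$, because $\bar h$ preserves the degrees in question. Since $|\varpi|<1$, every weight occurring in $\overline{\Delta y}$ is at most every weight occurring in $\bar y$. Hence $\delta(m+1)\ge\delta(m)$. If equality holds, only one weight occurs in $\bar y$; that is, $\bar\CE_m$ is the direct sum of its intersections with the blocks.

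Suppose that $\delta(m)=\delta(m+1)=\delta(m+2)$. Then both $\bar y$ and $\overline{\Delta y}$ have a single weight, the same for both. Each is the reduction of the component of $y$ of that weight, so they are equal. Thus $\bar\CE_{m+1}=\bar h\,\sigma\bar\CE_m$. By Proposition \ref{Crit} this cannot hold for all large $m$, and the claim follows.

\emph{Step 3: the local condition.} So there is a break $s$ with $\delta_s(m+1)>\delta_s(m)$ for infinitely many $m$. Take $m$ so large that $g^{\pm1}$, $h^{\pm1}$ and $a^{\pm1}$ have no poles in the residue discs of the $\sigma^lx_i$ for any $l\ge m$. Then $\bar\CE_m$ and $\bar\CE_{m+1}$ differ only at the points $\sigma^mx_i$, where $\bar\CE_m$ is the standard lattice. The stalk of $\bar\CE_{m+1}$ there meets the span of $e_1,\dots,e_s$ in a lattice of some index $\nu_i$ relative to the standard one, and $\sum_i\nu_i=\delta_s(m+1)-\delta_s(m)\ge1$. The $\nu_i$ are bounded, so we may fix them while keeping infinitely many $m$. Lifting a basis of that lattice and truncating gives a Laurent polynomial
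$$u_i\in{\textstyle\bigwedge^s}\bigl(g^{-1}\Lambda_i(\pi_m(P))\bigr)$$
such that all coefficients of $z^{\nu_i}u_i-e$ are at most some $\vartheta<1$.

\emph{Step 4: iteration.} Let $\Xi$ be $\bigwedge^s(h\Delta)$ divided by the eigenvalue of $\bigwedge^s\Delta$ on $e$, and put $\Xi_j:=\Xi\cdot\sigma\Xi\cdots\sigma^{j-1}\Xi$. These matrices have entries in $O$. By (\ref{Eigen}) and induction, $|\Xi_je-a_je|\le\epsilon$ with $a_j:=a\cdot\sigma a\cdots\sigma^{j-1}a$. Put $w:=ge$, choose $c\in K$ with $|c|=|w|$, and let $\bar w$ be the reduction of $w/c$. Then $g\Xi_je/c$ is a scalar multiple of $\tau_j\sigma^jw$, and it reduces to $\bar a_j\bar w$. Let $w'$ be its expansion at the points $\sigma^lx_i$. For large $m$ this satisfies (a). By (\ref{Cocycle}) the element $g\Xi_j\sigma^j(u_i)/c$ lies in $\bigwedge^s\Lambda_i(\pi_l(P))$, which gives (b).
\end{Proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
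\section{Intersection numbers}
\label{IN}

Fix a chart $U$. Let $S^\circ$ be the component of $S$ that it dominates and $\BK$ an algebraic closure of $k(U)$. A \emph{model} is a normal projective variety whose function field is a finite extension of $k(U)$ in $\BK$. A \emph{divisor} is a $\BQ$-Cartier divisor on some model, identified with its pullbacks. Intersection numbers on a model are divided by its generic degree over the stack $S^\circ$, so that they do not depend on the model. Degrees of rational maps to $Y$ are normalized in the same way.

A \emph{valuation} is a real valuation of $\BK$ which is trivial on $k$. It defines a point of $U$ over the completion of $\BK$. A divisor $D$ defines a function on valuations, namely the value of a local equation at the center, and $D$ is effective if and only if this function is $\ge0$. The minimum and the maximum of two divisors are divisors. In this sense $\partial$ is an effective, nef and big divisor.

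We say that a class $\alpha$ has \emph{size} $\le t$ if $t\partial-\alpha$ is $\BQ$-linearly equivalent to an effective divisor. Every class has finite size. If $|D|\le D_0$ for a divisor $D_0$ of size $\le t_0$, and if the $\alpha_i$ are nef of size $\le t_i$, then
\begin{equation}
\label{Est}
|D\cdot\alpha_1\cdots\alpha_{d-1}|\ \le\ t_0t_1\cdots t_{d-1}\,\partial^d.
\end{equation}

Let $L$ be an ample equivariant line bundle, and put $\xi_m:=q^{-m}\pi_m^*L$. This is a nef class on any model on which $\pi_m$ is a morphism. By Proposition \ref{Norm}, for $l\ge m$ the difference $\xi_l-\xi_m$ is represented by a divisor of absolute value $\le Cq^{-m}\partial$. In particular the $\xi_m$ have bounded size. By (\ref{Est}) all intersection numbers involving them converge as $m\to\infty$.

\begin{Prop}
\label{Degree}
The limit $c(S^\circ):=\lim q^{-md}\deg\pi_m$ exists and is positive, and $\lim\xi_m^d=c(S^\circ)\cdot L^d$. The limit is unchanged if $\pi_m$ is defined, for large $m$, by an arbitrary trivialization of $E$ over $\BK(X)$. In particular it is independent of the chart.
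\end{Prop}

\begin{Proof}
The existence and the formula follow from $\xi_m^d=q^{-md}\deg\pi_m\cdot L^d$. Another trivialization multiplies $\pi_m$ by $\gamma^{[m]}$ for some $\gamma\in G(\BK(X))$. The first $b$ coefficients of $(\gamma^{\pm1})^{[m]}$ are quotients of elements of a finite dimensional $k$-subspace of $\BK$ which is independent of $m$. So $\log|\gamma^{[m]}|_b$ is bounded by a divisor of bounded size. By Lemma \ref{Distort} and (\ref{Est}), the number $\xi_m^d$ changes by $O(q^{-m})$.

For the positivity take $L=\omega$. Apply Lemma \ref{Theta} to the image of $U$, with $N'_k\subset X^\circ$. On a suitable model $\beta^*\CO(1)$ is nef and big. The point $\sigma^m(\beta)$ is the image of $H^0(\CV_m(a\infty))$ under restriction to $N'$, followed by the matrix $\iota$ of the level structure, which does not depend on $m$. Choose a divisor $D$ on $X_k$ prime to $N'$ and to all $\sigma^jx_i$ with $\CV_0(a\infty)\subset V(D)$. Then $H^0(\CV_m(a\infty))$ is the kernel of the surjection
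$$H^0\Bigl(V\bigl(D+b\textstyle\sum_{j<m}\sum_i\sigma^jx_i\bigr)\Bigr)\ \longrightarrow\ V(D)/\CV_0(a\infty)\ \oplus\ \displaystyle\bigoplus_{j<m}\bigoplus_i z^{-b}V[[z]]/\Lambda_i(\pi_j),$$
whose source is defined over $k$. Hence the Pl\"ucker coordinates of $\sigma^m(\beta)$ are multilinear forms over $k$ in the minors of $\iota$ and in the Pl\"ucker coordinates of the quotients on the right. So there is a fixed nef class $\alpha$ such that $\alpha+\sum_{j<m}q^j\xi_j-q^m\beta^*\CO(1)$ is effective for all $m$. Taking top self-intersections, dividing by $q^{md}$ and passing to the limit gives
$$(q-1)^{-d}\,c(S^\circ)\,\omega^d\ \ge\ (\beta^*\CO(1))^d\ >\ 0.$$
\end{Proof}

We also need the following Hilbert--Samuel formula, a special case of \cite[Ch.\,5]{YZ}.

\begin{Lem}
\label{HS}
Let $K_1/k$ be a function field of dimension $d$ and $\ell$ a line over $K_1$. Let $\alpha_m$ be nef $\BQ$-line bundles with generic fiber $\ell$ on normal projective models of $K_1$, and let $\gamma$ be an effective nef and big divisor on such a model. Suppose that the norms defined by the $\alpha_m$ converge to a norm $\|\cdot\|$, with logarithmic error at most $\epsilon_m\gamma$ and $\epsilon_m\to0$. Then the spaces
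$$R_j\ :=\ \{f\in\ell^j : \|f\|\le1\hbox{ at all valuations}\}$$
are finite dimensional, and $\lim d!\,j^{-d}\dim R_j=\lim\alpha_m^d$, with intersection numbers taken on models of $K_1$. If this limit is positive, then $\bigoplus_jR_j$ contains the section ring of a big divisor.
\end{Lem}

\begin{Proof}
We may take $\epsilon_m$ rational. Then $H^0(j(\alpha_m-\epsilon_m\gamma))\subset R_j\subset H^0(j(\alpha_m+\epsilon_m\gamma))$. The divisor on the right has volume $(\alpha_m+\epsilon_m\gamma)^d$. By Siu's inequality \cite[Thm.\,2.2.15]{La}, the one on the left has volume at least $\alpha_m^d-d\epsilon_m\,\alpha_m^{d-1}\gamma$. Let $m$ tend to infinity.
\end{Proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The K\"ocher principle}
\label{KP}

We keep the notation of Section \ref{IN}.

\begin{Thm}
\label{Koecher}
Let $f\in H^0(U,L_S)$. If $\|f\|\le1$ at all valuations of good reduction, then $\|f\|\le1$ at all valuations.
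\end{Thm}

After taking a power we may assume that $L$ is very ample. For any divisor $D$ put
$$I(D)\ :=\ \lim_{m\to\infty}D\cdot\xi_m^{d-1}.$$
We first express $I$ by a measure, and then show in three lemmas that this measure does not see the points of bad reduction.

Let $\bar A$ be the integral closure of $A$ in $\BK$. Let $\CX$ be the space of multiplicative seminorms on $\bar A$ which are trivial on $k$ and satisfy $\partial=1$. It is compact by Tychonoff's theorem. Every valuation with $\partial>0$ is a multiple of one in $\CX$, and those with $\partial=0$ have good reduction.

\begin{Lem}
\label{Measure}
There is a positive Radon measure $\mathsf m$ on $\CX$, concentrated on the valuations, such that:
\begin{itemize}
\item[(a)] $\int D\,d\mathsf m=I(D)$ for every divisor with $|D|\le C\partial$ that extends continuously to $\CX$.
\item[(b)] $\int\psi\,d\mathsf m\le I(\psi)$ for every divisor with $0\le\psi\le\partial$.
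\end{itemize}
\end{Lem}

\begin{Proof}
The continuous functions in (a) form a $\BQ$-vector space containing the constant function $\partial=1$, and $I$ is positive on it. The theorems of Hahn--Banach and Riesz give a measure satisfying (a).

For $0\neq b\in\bar A$ and an integer $t>0$ put $\chi_t:=\min\{\partial,\,t^{-1}\max\{0,-\log|b|\}\}$. This divisor is continuous on $\CX$, equals $1$ near the set $\{|b|=0\}$, and satisfies $I(\chi_t)=O(1/t)$. So that set has measure zero. As $\bar A$ is countable, $\mathsf m$ is concentrated on the valuations.

In (b), choose $b$ such that the model carrying $\psi$ contains the normalization of $U$ away from the zeros of $b$, and such that $\psi$ is trivial there. Then $\psi$ is continuous on $\{|b|\neq0\}$, so $\max\{\psi,\chi_t\}$ is continuous on $\CX$. By (a) we get $\int\psi\,d\mathsf m\le I(\psi)+I(\chi_t)$. Let $t$ tend to infinity.
\end{Proof}

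Fix a representation $W=\bigwedge^sV$ and integers $\nu_i$ with $\sum_i\nu_i\ge1$. Choose $b\ge1$ such that for all $y\in Y$ the lattices $z^{\nu_i}y_iW[[z]]$ lie between $z^bW[[z]]$ and $z^{-b}W[[z]]$. Put $J:=(W[z]/z^b)^n$. The conditions
\begin{equation}
\label{Incid}
w_i\ \in\ z^{\nu_i}y_iW[[z]]\qquad(1\le i\le n)
\end{equation}
define a closed subscheme of $Y\times\BP(J)$ over $k$. Let $Q^\circ\subset\BP(J)$ be the open subset over which its fibers have dimension $\le d-2$.

\begin{Lem}
\label{Codim}
Let $\kappa\supset k$ be algebraically closed and $0\neq\bar w\in W\otimes\kappa(X)$. There is a finite set $\Sigma\subset X(\kappa)$ such that $Q^\circ$ contains every $w\in J\otimes\kappa$ whose $n$ constant terms are non-zero multiples of values of $\bar w$ at points outside $\Sigma$.
\end{Lem}

\begin{Proof}
By Borel's fixed point theorem, the closure of the $G$-orbit of the line spanned by $\bar w$ contains a $B$-stable line, over an algebraic closure of $\kappa(X)$. Its weight $\chi$ is dominant. By constructibility the same holds, with the same $\chi$, for the values of $\bar w$ outside a finite set $\Sigma$.

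The dimension of the fiber over $w$ is upper semicontinuous. It is invariant under rescaling $z$, under scalars and under $G$, acting separately on each $w_i$. So we may first replace each $w_i$ by its constant term, and then by a $B$-eigenvector of weight $\chi$.

Let $B_u$ be the unipotent radical of $B$. The variety $Y_i$ is the finite union of its intersections with the orbits $B_u((z))\,z^{\lambda_i}$. Such an intersection is non-empty only if $\lambda_i\le\mu_i$, and then it has codimension $\langle\rho,\mu_i-\lambda_i\rangle$; see \cite[Thm.\,3.2]{MV}, \cite{NP}. On it, condition (\ref{Incid}) reads $\langle\chi,\lambda_i\rangle\le-\nu_i$. So the fiber is a union of pieces of codimension $\langle\rho,\mu-\lambda\rangle$, where $\lambda=\sum_i\lambda_i$ satisfies $\langle\chi,\lambda\rangle\le-1$.

If this codimension were at most $1$, then $\mu-\lambda$ would be zero or a simple coroot. As $G'$ is almost simple, every simple coroot occurs in the non-zero dominant element $\mu$ with coefficient $\ge1$. Hence $\lambda$ would be a non-negative combination of simple coroots, and $\langle\chi,\lambda\rangle\ge0$. This is a contradiction.
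\end{Proof}

By Raynaud--Gruson \cite[Cor.\,5.7.10]{RG}, a bound on the fiber dimension over an open subset holds everywhere for the strict transform under a suitable blowup with center outside that subset. So there is a blowup $Q\to\BP(J)$, an isomorphism over $Q^\circ$, and a closed subscheme $\CZ\subset Y\times Q$ which is given by (\ref{Incid}) over $Q^\circ$ and all of whose fibers over $Q$ have dimension $\le d-2$. Fix an ample line bundle $\eta$ on $Q$.

\begin{Lem}
\label{Fibers}
There is a constant $C$ such that $L^{d-1}\cdot\Pi\le C\,\eta\cdot L^{d-2}\cdot\Pi$ for every projective variety $\Pi$ of dimension $d-1$ with a morphism to $\CZ$.
\end{Lem}

\begin{Proof}
We can cover $Q$ by finitely many open sets $\{u\neq0\}$, with $u\in H^0(Q,\eta^a)$, over each of which some $d-1$ sections of $L$ have no common zero on $\CZ$. After replacing $u$ by a power, it vanishes on the base scheme of these sections in $\CZ$. Choose an open set that meets the image of $\Pi$. On the normalized blowup of the base scheme in $\Pi$ we have $L=M+\Phi$, where $M$ is generated by $d-1$ sections, and both $\Phi$ and $a\eta-\Phi$ are effective. Then $M^{d-1}=0$, and so
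$$L^{d-1}\ =\ \Phi\cdot\sum_iL^iM^{d-2-i}\ \le\ (d-1)\,a\,\eta\cdot L^{d-2}.$$
\end{Proof}

\begin{Lem}
\label{Null}
Almost every point of $\CX$ is a valuation of good reduction.
\end{Lem}

\begin{Proof}
Fix $W$ and $(\nu_i)$ as above and an element $w\in W\otimes\CO(X^\circ)\otimes_k\BK$. Constants may depend on these data. For $m,j\ge1$ and $l:=m+j$ let $p\in\BP(J)(\BK)$ be the class of $(\tau_j\sigma^jw)^{[l]}$. If $p$ is undefined or not in $Q^\circ$, put $\psi_{m,j}:=0$. Otherwise we get a morphism $(\pi_l,p)$ from a model to $Y\times Q$. Let $\Phi$ be the divisor defined by the pullback of the ideal of $\CZ$, with $\Phi=\infty$ if that pullback is zero, and put
$$\psi_{m,j}\ :=\ \min\{\partial,\ \Phi/j\}.$$
We claim that
\begin{equation}
\label{Test}
I(\psi_{m,j})\ \le\ Cq^{-m}+C/j.
\end{equation}

The poles of the coefficients of $(\tau_j\sigma^jw)^{[l]}$ are bounded by $q^j$ times a fixed divisor. Hence $p^*\eta$ has size $\le Cq^j$. The divisor $\psi:=\psi_{m,j}$ is effective, and its support maps to $\CZ$. By Lemma \ref{Fibers} and (\ref{Est}),
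$$\psi\cdot\xi_l^{d-1}\ \le\ Cq^{-l}\,\psi\cdot p^*\eta\cdot\xi_l^{d-2}\ \le\ Cq^{j-l}\ =\ Cq^{-m}.$$
Next, choose $a$ such that the ideal of $\CZ$ twisted by $(L\boxtimes\eta)^a$ is globally generated, and put $\alpha:=a(\pi_l^*L+p^*\eta)$. Then $\alpha+j\partial-\min\{j\partial,\Phi\}$ is globally generated. So $\psi$ is the difference of the two nef classes $\alpha/j+\partial$ and $\alpha/j+\partial-\psi$, both of size $\le Cq^l/j$. For $l'\ge l$ the class $\xi_{l'}-\xi_l$ is represented by a divisor bounded by $Cq^{-l}\partial$. Thus (\ref{Est}) gives $|\psi\cdot(\xi_{l'}^{d-1}-\xi_l^{d-1})|\le C/j$. This proves (\ref{Test}).

Let $\CX_m$ be the set of valuations in $\CX$ at which $\psi_{m,j}=1$ for all large $j$. By Lemma \ref{Measure} and Fatou's lemma, $\mathsf m(\CX_m)\le Cq^{-m}$. So the valuations lying in infinitely many $\CX_m$ form a null set. There are only countably many data $(W,(\nu_i),w)$. It therefore suffices to show that each valuation $v\in\CX$ of bad reduction lies in infinitely many $\CX_m$ for some choice of data.

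Take the data given by Proposition \ref{Bad} with $K_0=\BK$, and a large $m$ with the property stated there. By part (a) and Lemma \ref{Codim}, the reduction of $p$ at $v$ lies in $Q^\circ$ for all $j$. Near that point $\CZ$ is defined by (\ref{Incid}), so part (b) gives $\Phi(v)\ge q^j\log(1/\vartheta)-\log C'$. This exceeds $j$ for large $j$; hence $v\in\CX_m$.
\end{Proof}

\begin{Proofof}{Theorem \ref{Koecher}}
Put $D_m:=\max\{0,\log\|f\|_m\}$ and $D:=\max\{0,\log\|f\|\}$. The $D_m$ are divisors on models of $k(U)$. They are continuous on $\CX$ and bounded by $C\partial$, and $|D-D_m|\le Cq^{-m}\partial$. By Lemma \ref{Null} the function $D$ vanishes almost everywhere. Hence $I(D_m)\to0$, and so $D_m\cdot\xi_m^{d-1}\to0$ by (\ref{Est}).

The class $\xi'_m:=\xi_m+D_m$ is nef, because $q^m\xi'_m$ is generated by $\pi_m^*H^0(Y,L)$ and $f^{q^m}$. The Khovanskii--Teissier inequality \cite[Thm.\,1.6.1]{La} says that
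$$(\xi'_m)^d\cdot(\xi_m^d)^{d-1}\ \le\ (\xi'_m\cdot\xi_m^{d-1})^d.$$
As $\lim\xi_m^d>0$, it follows that $\lim(\xi'_m)^d\le\lim\xi_m^d$. Let $R_j\subset R'_j$ be the spaces of rational sections of $L_S^j$ on $U$ whose norm is everywhere $\le1$, respectively $\le e^{jD}$. By Lemma \ref{HS} the graded rings $R\subset R'$ have the same positive volume.

Suppose that $D\neq0$. Then $D_m-Cq^{-m}\partial$ takes a positive value for some $m$. So it has a positive coefficient at a prime divisor $\Pi$ on a model of $k(U)$, and $D({\rm ord}_\Pi)>0$. Trivialize $L_S$ by $f$, and form the Newton--Okounkov bodies of $R$ and $R'$ for a flag beginning with $\Pi$. Both rings contain the section ring of a big divisor, so the volumes of these convex bodies compute the volumes of the rings \cite{KK}, \cite[Thm.\,2.13]{LM}. The first body has non-empty interior, and its first coordinate is everywhere $\ge D({\rm ord}_\Pi)$. The second contains the first and also the origin, because $f\in R'_1$. So it has larger volume, which is a contradiction.
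\end{Proofof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Modular forms}
\label{MF}

\begin{Def}
For an equivariant vector bundle $\CF$ on $Y_k$ we call $\CM_N(\CF):=H^0(S_N,\CF_S)$ the space of \emph{modular forms of weight $\CF$ and level $N$}. The \emph{ring of modular forms} is $\CR_N:=\bigoplus_{j\ge0}\CM_N(\omega^j)$.
\end{Def}

Let $d_1,d_2,\dots$ be the degrees of the basic invariants of the Weyl group of $G'$, and put
$$\vol_N\ :=\ |G'(\CO_N)|\cdot\prod_i\zeta_X(1-d_i).$$
Let $K_N\subset G'(\BA)$ be the principal congruence subgroup of level $N$. The next two statements are proved in Sections \ref{One} and \ref{Many}.

\begin{Prop}
\label{Irred}
The stack $S$ is irreducible.
\end{Prop}

\begin{Prop}
\label{Const}
We have $c(S)=\vol_N$.
\end{Prop}

\begin{Thm}
\label{Finite}
The space $\CM_N(\CF)$ is finite dimensional for every $\CF$ and every $N$. In particular $H^0(S,\CO_S)=k$.
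\end{Thm}

\begin{Proof}
By Proposition \ref{Irred} a modular form is determined by its restriction to one chart $U$. Embed $\pi_0^*\CF$ into a free module over $A$. By Lemma \ref{Growth}, each coordinate $f\in A$ of a modular form satisfies $|f|\le e^{C\partial}$ at all points of good reduction, with $C$ independent of the form. Form the spaces $R_j$ of Lemma \ref{HS} for $k(U)$ and the canonical norm on $\omega_S$. By Proposition \ref{Degree} their sum contains the section ring of a big divisor. So there are $j>0$ and $0\neq f_0\in R_j$ with $\|f_0\|\le e^{-C\partial}$. This bound also shows that $f_0$ is regular on $U$. By Theorem \ref{Koecher} the product $ff_0$ lies in the finite dimensional space $R_j$. The last assertion follows because $H^0(S,\CO_S)$ is a domain.
\end{Proof}

\begin{Thm}
\label{Dim}
Assume that $N\neq\varnothing$, and let $L$ be an ample equivariant line bundle on $Y$. Then $\CM_N(L^j)$ is the space of all rational sections of $L_S^j$ whose canonical norm is $\le1$ at all valuations, and
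$$\dim_k\CM_N(L^j)\ =\ \vol_N\cdot L^d\cdot\frac{j^d}{d!}+o(j^d)\qquad(j\to\infty).$$
\end{Thm}

\begin{Proof}
Modular forms have norm $\le1$ by Proposition \ref{Norm} and Theorem \ref{Koecher}. Conversely, a rational section of norm $\le1$ is regular along every prime divisor of $S$ by Proposition \ref{Norm}, and hence regular.

We claim that the automorphism group of a geometric generic point of $S$ is trivial. It acts faithfully on the fiber of the tower $(S_{N'})_{N'\ge N}$, so it embeds into $K_N$. All $S_{N'}$ are irreducible, so the fundamental group of the generic gerbe of $S$ surjects onto $K_N$. The image is therefore a finite normal subgroup of $K_N$. Its centralizer is open, and so its components at all places are central in $G'$. An automorphism is thus a morphism from the curve to the finite center of $G'$. It is constant, and it is trivial over $N$. This proves the claim.

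Now average the $\BQ$-line bundles $\xi_m$ and the divisor $\partial$ over the Galois group of a Galois closure of $k(U)/k(S)$. The averages descend to nef classes on models of $k(S)$. The canonical norm depends only on the point of $S$, so the averaged norms still converge to it. By (\ref{Est}) the limit of the self-intersections is unchanged. Lemma \ref{HS} and Proposition \ref{Degree} give
\begin{equation}
\label{DimC}
\lim_{j\to\infty}\ d!\,j^{-d}\dim_k\CM_N(L^j)\ =\ c(S)\cdot L^d.
\end{equation}
So far Proposition \ref{Const} has not been used. It now finishes the proof.
\end{Proof}

\begin{Thm}
\label{Ring}
The modular forms define an open embedding $|S|\hookrightarrow\Proj\CR_N$. The ring $\CR_N$ is a normal domain which is not noetherian, and in particular not finitely generated.
\end{Thm}

\begin{Proof}
The ring $\CR:=\CR_N$ is a normal domain because $S$ is normal and irreducible. Let $S_1\subset S$ be non-empty, quasi-compact and open. Consider the ring generated by the sections of $\Theta$ from Lemma \ref{Theta}. Its $G(\CO_{N'})$-invariants in degrees divisible by $q-1$ form a finitely generated subring $R_0\subset\CR$, which defines a quasi-finite morphism $|S_1|\to\Proj R_0$. Let $R_1$ be the integral closure of $R_0$ in $\CR$. It is normal and finite over $R_0$. Every rational function on $S$ becomes integral over $R_0$ after multiplication by a non-zero homogeneous element of $R_0$, and then it lies in $R_1$ by the normality of $S$. Hence $|S_1|\to\Proj R_1$ is birational and quasi-finite. By Zariski's main theorem it is an open embedding.

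Let $f\in R_1$ be homogeneous of positive degree with $\varnothing\neq D_+(f)\subset|S_1|$. Let $|S|_f\subset|S|$ be the locus where $f\neq0$. The morphism $|S|_f\to D_+(f)$ is separated and birational and has a section, so it is an isomorphism. The inclusions $R_{1,(f)}\subset\CR_{(f)}\subset\CO(|S|_f)$ are therefore equalities, and $|S|_f=\Spec\CR_{(f)}$. As $S_1$ and $f$ vary, these open sets cover $|S|$. This proves the first assertion.

It remains to see that $S$ is not quasi-compact. Since $\mu$ lies in the coroot lattice, there are weights $\lambda_i$ of the representations of the dual group with highest weights $\mu_i$ such that $\sum_i\lambda_i=0$. By Lang's theorem there is a $T$-shtuka with modifications $\lambda_i$. After twisting by a $T$-bundle on $X$ with level structure, its determinant is $E^\ab$. Twisting further by $(T\cap G')$-bundles of increasing degree gives points of $S$ of unbounded instability.
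\end{Proof}

\begin{Rem}
\rm Choose the determinants compatibly for all levels. Then $G'(\BA)$ acts on the tower $(S_N)_N$ by modifications at closed points of $X$; see \cite[\S2]{Va}. These are isomorphisms near the legs, so the action lifts to every $\CF_S$. By Theorem \ref{Finite}, the space $\varinjlim_N\CM_N(\CF)$ is an admissible representation of $G'(\BA)$ whose $K_N$-invariants are $\CM_N(\CF)$. Thus the Hecke operators act on finite dimensional spaces, as in \cite[\S6]{Pi}.
\end{Rem}

\begin{Rem}
\rm For Drinfeld's shtukas of rank $r\ge2$ we have $G=\GL_r$ and $Y=\BP^{r-1}\times\BP^{r-1}$. For $N\neq\varnothing$ and $a,b>0$, Theorem \ref{Dim} becomes
$$\dim_k\CM_N\bigl(\CO(ja,jb)\bigr)\ \sim\ |\SL_r(\CO_N)|\cdot\zeta_X(-1)\cdots\zeta_X(1-r)\cdot\frac{(ab\,j^2)^{r-1}}{(r-1)!^2}.$$
For $r=2$ this has the shape of the main term for Hilbert modular forms over a real quadratic field.
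\end{Rem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The special case of one leg}
\label{One}

In this section $n=1$. Then $Y$ contains the base point $o$ of the affine Grassmannian, which is fixed by $H$. Its preimage $S^0\subset S$ consists of the shtukas without modification. By \cite[Prop.\,2.16]{Va} this is the discrete stack of $G$-bundles on $X$ with level structure and given determinant. Thus
$$S^0\ =\ G'(F)\backslash G'(\BA)/tK_Nt^{-1}$$
for some $t\in T(\BA)$. The Tamagawa number of $G'$ is $1$ by Harder \cite{Ha}. Together with the functional equation of $\zeta_X$ this gives
\begin{equation}
\label{Mass}
\sum_{P\in S^0}\frac1{|{\rm Aut}\,P|}\ =\ \vol_N.
\end{equation}

\begin{Prop}
\label{Count}
For every component $S^\circ$ of $S$ we have $c(S^\circ)=\sum_{P\in S^0\cap S^\circ}|{\rm Aut}\,P|^{-1}$.
\end{Prop}

\begin{Proof}
Take a chart dominating $S^\circ$ and a very ample equivariant $L$. Let $\Phi$ be the exceptional divisor of the blowup of $Y$ at $o$. Then $m_o:=-(-\Phi)^d$ is the multiplicity of $Y$ at $o$. Put $\psi_m:=q^{-m}\pi_m^*\Phi$, so that
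$$-(-\psi_m)^d\ \longrightarrow\ c(S^\circ)\,m_o.$$
As $\xi_m-\psi_m$ is nef, $\psi_m$ is a difference of nef classes of bounded size. The function $\Phi$ is minus the logarithm of the norm of the equivariant homomorphism $L^{-1}\to H^0(Y,L\otimes\mathfrak m_o)^\vee\otimes\CO_Y$. The proof of Proposition \ref{Norm} therefore shows that the $\psi_m$ converge to a function $\psi\ge0$ which is independent of the chart, with $|\psi-\psi_m|\le Cq^{-m}\partial$. All these functions are finite and continuous on $\CX$, because $\pi_m^{-1}(o)$ consists of closed points of $U$.

For $P\in S^0\cap S^\circ$ let $\psi_P$ be the exceptional divisor of the blowup of $S$ at $P$. As a function it is positive exactly at the points of good reduction with center $P$, and these form an open subset of $\CX$. Since $S$ at $P$ is \'etale locally $Y$ at $o$, we have $-(-\psi_P)^d=m_o/|{\rm Aut}\,P|$.

We claim that $\psi=\sum_P\psi_P$. At a point of good reduction this is clear from a chart with $\partial=0$. Conversely, suppose that $\psi>0$ at some point. Then $\pi_m$ reduces to $o$ there for all large $m$, so $\bar\CV_{m+1}=\bar\CV_m$. By Proposition \ref{Crit} the point has good reduction, and the claim follows.

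Let $\epsilon>0$. The compact set $\{\psi\ge\epsilon\}\subset\CX$ is covered by finitely many of the open sets $\{\psi_P>0\}$. So for every sufficiently large finite set $\Sigma$, the divisor $\psi_\Sigma:=\sum_{P\in\Sigma}\psi_P$ satisfies $0\le\psi-\psi_\Sigma\le\epsilon\partial$. Put $r_m:=\psi_m-\psi_\Sigma$ and write
$$\psi_m^d-\psi_\Sigma^d\ =\ r_m\cdot\psi_m^{d-1}+r_m\cdot\psi_\Sigma\cdot\sum_i\psi_m^i\psi_\Sigma^{d-2-i}.$$
By (\ref{Est}) the first term is $O(\epsilon+q^{-m})$, with a constant independent of $\Sigma$. For the second put $r'_m:=\max\{0,r_m-Cq^{-m}\partial\}$. Then $0\le r'_m\le\psi-\psi_\Sigma$, so $r'_m$ and $\psi_\Sigma$ have disjoint supports. As $|r_m-r'_m|\le Cq^{-m}\partial$, the second term tends to $0$ for fixed $\Sigma$. Finally, the $\psi_P$ have pairwise disjoint supports. Hence $c(S^\circ)=\sum_{P\in\Sigma}|{\rm Aut}\,P|^{-1}+O(\epsilon)$.
\end{Proof}

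\begin{Lem}
\label{Conn}
All points of $S^0$ lie in the same component of $S$.
\end{Lem}

\begin{Proof}
Let $\theta$ be the highest root and $u\colon\mathbb G_a\to G'$ its root subgroup. Then $\theta^\vee\le\mu$, so $u(s/z)$ defines a point of $Y$ for all $s$. Let $P_a\in S^0$ be the point given by $a\in G'(\BA)$. Choose a divisor $D>0$ on $X$ such that $u$ maps the ad\`eles vanishing along $D$ into $atK_Nt^{-1}a^{-1}$. Twisting by $\CO(-D)$-torsors defines a family of $G$-bundles with level structure over the vector group $H^1(X,\CO(-D))$. Its $\BF_q$-valued points are the $P_{u(y)a}$ for $y\in\BA$.

Let $\epsilon\in H^1(X_k,\CO(-D))$ be the class of the polar part $1/z$ at the leg. Over the curve
$$\{(y,s)\in H^1(X,\CO(-D))_k\times\BA^1_k\ :\ \sigma y-y=s\epsilon\}$$
the family is a shtuka with modification $u(\pm s/z)$. The curve is a torsor over the $s$-line under the finite group $H^1(X,\CO(-D))$. A non-zero linear form on this group is a rational differential $\eta$ on $X$. The corresponding quotient covering is $y^q-y=s\cdot{\rm Res}(\eta/z)$. This residue is non-zero because the leg lies over the generic point of $X$, so the covering is connected. Hence the curve is connected, and $P_a$ and all $P_{u(y)a}$ lie in the same component.

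The component of $P_a$ is thus a locally constant function of $a$ which is left invariant under $G'(F)$ and $u(\BA)$. By weak approximation, the closed subgroup that these generate contains all $G'(F_v)$-conjugates of $u(F_v)$ for every place $v$. As $G'$ is split and simply connected, these conjugates generate $G'(F_v)$. So the subgroup is $G'(\BA)$, and the function is constant.
\end{Proof}

Since $c(S^\circ)>0$, Proposition \ref{Count} shows that every component of $S$ meets $S^0$. With Lemma \ref{Conn} and (\ref{Mass}) this proves Propositions \ref{Irred} and \ref{Const} for one leg.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The case of several legs}
\label{Many}

We use \emph{iterated} shtukas, in which $\tau$ is given as a chain of modifications, one for each leg. Their stack over $(X\smallsetminus N)^n$ is \'etale locally isomorphic to the global convolution variety \cite[Thm.\,2.20]{Va}. So it is flat with geometrically normal fibers. For distinct legs it agrees with the stack of shtukas. Where legs coincide, it maps to the stack of shtukas with the coweights added, by a proper birational morphism with connected fibers.

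\medskip
\begin{Proofof}{Proposition \ref{Irred}}
The stack $S$ is non-empty, since it contains the $T$-shtukas from the proof of Theorem \ref{Ring}. Suppose that it is disconnected. Spread out the determinant and two components over a normal irreducible variety which is finite over an open subset of $X^n$. The total space is normal, so the closures of the two components are disjoint and open. By flatness their images are open. The points $(\sigma^{a_1}x_1,\dots,\sigma^{a_n}x_1)$ with distinct integers $a_i$ are Zariski dense in $X_k^n$. So for one such point and some determinant, the stack of shtukas with these legs is disconnected.

Replacing $E$ by its modification at one leg $y$ defines the partial Frobenius morphism. It is a universal homeomorphism onto a stack of iterated shtukas in which $y$ is replaced by $\sigma y$; see \cite[\S3]{VL}. Apply it to the leg with the smallest exponent, and merge two legs whenever they meet. Neither operation changes the set of connected components. After finitely many steps one leg is left. This contradicts Section \ref{One}.
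\end{Proofof}

\begin{Proofof}{Proposition \ref{Const}}
Let $\kappa$ be an algebraic closure of $F$ and $O:=\kappa[[\varpi]]$. Choose $n$ points of $X(O)$ which together lie over the generic point of $X^n$ and which all reduce to the tautological point of $X(\kappa)$. Embed $k$ into an algebraic closure of $\kappa((\varpi))$ so that these become the legs. The degrees defining $c(S)$ and the dimensions of the spaces of modular forms are unchanged by extension of the base field. The determinant extends over $O$, because the stack of $G/G'$-shtukas is a disjoint union of finite \'etale stacks over the base.

Let $S_O$ be the stack of iterated shtukas over $O$ with this determinant. It is normal and flat. Its closed fiber is integral, and it is proper and birational over the stack $S_\kappa$ of shtukas with one leg bounded by $\mu$. The bundle $\omega_S$ extends to $S_O$, and on the closed fiber it comes from $S_\kappa$. By flatness of the convolution variety, the number $\omega^d$ is the same for both data. Raising the level multiplies $c(S)$ and $\vol_N$ by the same factor. So we may assume that $N\neq\varnothing$ and that $S_O$ is a scheme near the generic point $\zeta$ of its closed fiber.

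\emph{Upper bound.} By Theorem \ref{Finite} the sections of $\omega_S^j$ on the generic fiber form a finite dimensional space. Those regular at $\zeta$ are regular on all of $S_O$, and they form an $O$-lattice in this space. The reduction of the lattice embeds into $H^0(S_\kappa,\omega_S^j)$. Formula (\ref{DimC}) for both fibers now gives $c(S)\le c(S_\kappa)=\vol_N$.

\emph{Lower bound.} Let $K_1$ be the function field of $S_O$. Choose a finite extension $K_2$ such that $E$ is trivial over $K_2(X)$. Let $O_2$ be the integral closure in $K_2$ of the local ring at $\zeta$. For each maximal ideal $v$ of $O_2$ let $\kappa_v$ be the residue field and $e_v:={\rm ord}_v(\varpi)$. Then
$$[K_2:K_1]\ =\ \sum_ve_v\,[\kappa_v:\kappa(S_\kappa)].$$
Consider the semilocal Dedekind ring of $X\times\Spec O_2$ at the generic points of the closed fibers. A generic reduction of $E$ to $B$ extends over it by properness, and $B$-bundles over a semilocal ring are trivial. So we can trivialize $E$ there.

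For large $m$ this trivialization is defined along the $m$-th Frobenius twists of the legs. It then defines $\pi_m$ as an $O_2$-valued point of the convolution variety $Y_O$ for these twisted legs. The generic fiber of $Y_O$ is $Y$, and its closed fiber $Y_\kappa$ is integral and birational to the Schubert variety of $\mu$. By Proposition \ref{Degree} the maps $\pi_m$ are dominant on both fibers for large $m$. Hence every $v$ lies over the valuation of the function field of $Y_O$ defined by $Y_\kappa$, which has uniformizer $\varpi$. The fundamental inequality of valuation theory gives
$$[K_2:\kappa((\varpi))(Y)]\ \ge\ \sum_ve_v\,[\kappa_v:\kappa(Y_\kappa)].$$
Divide by $q^{md}[K_2:K_1]$ and let $m$ tend to infinity. By Proposition \ref{Degree}, applied on the generic fiber and to each $\kappa_v$, we obtain $c(S)\ge c(S_\kappa)=\vol_N$.
\end{Proofof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
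\end{document}
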